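# Hölder continuity for complex Hessian equations: a necessary and sufficient condition, and the sharp exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the complex $m$-Hessian equation on a compact Hermitian $n$-fold, with density $f\in L^p$. For every $p>1$, a bounded solution is Hölder continuous if and only if $f$ has mass $O(r^{2n-2m+\epsilon})$ on balls of radius $r$, for some $\epsilon>0$. For $p>n/m$, the sharp Hölder exponent is $\min\{\frac2m(1-\frac1p),\,2-\frac{2n}{mp}\}$. On Kähler manifolds this exponent is attained for every finite $p\ne\frac{n-1}{m-1}$. In particular, this settles the endpoint problem for the complex Monge–Ampère equation.

## 1. Introduction

Let $(X,\omega)$ be a compact connected Hermitian manifold of dimension $n$, and let $2\le m\le n$. For a real $(1,1)$-form $T$ put $\sigma_k(T)=T^k\wedge\omega^{n-k}/\omega^n$, and let $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$. Fix a smooth form $\chi$ with values in $\Gamma_m$. Write $dd^c=i\partial\bar\partial$, $\chi_u=\chi+dd^cu$ and $\omega_u=\omega+dd^cu$. We study

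$$\chi_u^m\wedge\omega^{n-m}=f\,\omega^n,\qquad f\ge0.\tag{1}$$

A *solution* is a bounded $(\chi,m)$-subharmonic function satisfying (1) in the pluripotential sense [KN2].

### Known results

For $m=n$ and $f\in L^p$, $p>1$, put $p^*=p/(p-1)$. Solutions are $C^\alpha$ for $\alpha<2/(np^*+1)$ on Kähler [D+] and Hermitian [LPT] manifolds. Hu and Zhou [HZ] recently reached every $\alpha<2/(np^*)$ in the Kähler case, and report that McCleerey announced the same result. Larger exponents are excluded by Pliś's example [Pl]. The case $\alpha=2/(np^*)$ is stated as open in [HZ].

For $m<n$, solutions are continuous when $p>n/m$ [DK, KN1]. In this range Xu [Xu] proved Hölder continuity with any exponent below
$$\frac{2(mp-n)}{mp(n+1)-n}.$$
The recent uniform estimates of [PSWZ] also require $p>n/m$. For smaller $p$ there may be no bounded solution; see [DKh], which also gives a necessary condition for Hölder continuity.

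For *real* Hessian equations, Labutin's potential estimate [La] characterizes Hölder continuity by the mass of balls. It rests on a Harnack inequality, which fails in the complex setting.

### New results

**Theorem A.** *Let $f\in L^p$ for some $p>1$. A solution of (1) is Hölder continuous if and only if there are $K,\epsilon>0$ such that*
$$\int_{B(x,r)}f\,\omega^n\le Kr^{2n-2m+\epsilon}\qquad(x\in X,\ 0<r\le1).\tag{2}$$
*If (2) holds and $\int f\omega^n>0$, then for some $c>0$ the equation with density $cf$ has a Hölder continuous solution.*

For example, let $f=\operatorname{dist}(\cdot,Y)^{-a}$, where $Y$ is a compact real submanifold of codimension $\ell$ and $0<a<\ell$. Then (2) holds exactly when $a<2m$. The condition $p>n/m$ covers only $a<\ell m/n$.

**Theorem B.** *Let $n/m<p\le\infty$, let $u$ solve (1) with $f\in L^p$, and put*
$$\alpha_*=\min\Big\{\frac2m\Big(1-\frac1p\Big),\ 2-\frac{2n}{mp}\Big\}.$$

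1. *$u\in C^\alpha(X)$ for every $0<\alpha<\alpha_*$. If $p=\infty$ and $m\ge3$, then $u\in C^{\alpha_*}(X)$.*
2. *If $d\omega=d\chi=0$, $p<\infty$ and $p\ne\frac{n-1}{m-1}$, then $u\in C^{\alpha_*}(X)$.*
3. *On every compact Kähler manifold, with $\chi=\omega$, and for every $\alpha\in(\alpha_*,1)$, some solution with $L^p$ density is not in $C^\alpha$.*

*The seminorms in parts 1 and 2 are bounded in terms of $X,\omega,\chi,m,p$, the exponent and $\|f\|_{L^p}$.*

For bounded $f$ the exponent thus rises from $2/(n+1)$ to $2/m$, independently of the dimension. For $m=n$, part 2 gives $u\in C^{2/(np^*)}$ for all $1<p<\infty$. We do not decide whether $\alpha_*$ is attained in the cases not covered by parts 1 and 2.

Theorem A rests on a local potential estimate. On $\mathbb C^n$ let $\beta=dd^c|z|^2$, $B_r=B(0,r)$, and
$$\|f\|_{(k)}=\sup_{x,\ 0<r\le1}r^{2k-2n}\int_{B(x,r)}f .$$

**Theorem C.** *For $1\le k\le n$ there are $\varepsilon_0,C,M>0$, depending only on $n$ and $k$, with the following property. Let $\omega$ be a Hermitian metric on $\mathbb C^n$ with $\|\omega-\beta\|_{C^2}\le\varepsilon_0$. Let $f>0$ be smooth, with $\|f\|_{(k)}\le1$ and $f\le e^\ell$, where $\ell\ge4$. If $\phi\in C^\infty(\bar B_1)$ satisfies $dd^c\phi\in\Gamma_k$, $\sigma_k(dd^c\phi)=f$ and $\phi|_{\partial B_1}=0$, then*
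$$\|\phi\|_\infty\le C\ell^M.$$

There are two main ideas. The first replaces the Harnack inequality. By induction on $k$, deep sublevel sets have small projections to $\mathbb C^{n-k+1}$. Such sets carry bounded plurisubharmonic (psh) functions with $k$ large eigenvalues, as in Catlin's property (P), and these allow us to localize.

The second is to work at the scale $\delta$ where the Hölder seminorm is attained. At that scale we construct a comparison function with one eigenvalue that is larger, by a factor $\delta^{-2}$, than the usual stability argument exploits.

## 2. Tools

The letters $c,C$ denote positive constants depending only on the fixed data. We write $|E|$ for volume, $[u]_\alpha$ for the Hölder seminorm, and $S\succeq T$ for $S-T\in\bar\Gamma_m$. A smooth $u$ is *admissible* if $\chi_u\in\Gamma_m$. Put
$$b=\frac{m-1}{n-1}.$$
We use the following known facts.

**(F1)** [Ga] The cone $\bar\Gamma_k$ is convex and contains the semipositive forms. For $T_1,\dots,T_k\in\bar\Gamma_k$ we have $T_1\wedge\dots\wedge T_k\wedge\omega^{n-k}\ge0$. In particular, $\sigma_k$ is superadditive on $\bar\Gamma_k$. Maclaurin's inequalities $\sigma_k^{1/k}\le\sigma_j^{1/j}$, $j\le k$, hold there.

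**(F2)** [CKNS, Ko] Let $\kappa>1$. Let $g\ge0$ be bounded and upper semicontinuous on a fixed closed ball in $\mathbb C^d$, with $\|g\|_{L^\kappa}\le1$. Then there is a smooth psh $\psi$ with $-1\le\psi\le0$ and $\det(\psi_{j\bar k})\ge cg$. This is Kołodziej's estimate for the Dirichlet problem, applied to a smooth majorant of $g$.

**(F3)** [CP] On a closed Euclidean ball with a Hermitian metric, and for smooth $f>0$, the equation $\sigma_k(dd^c\phi)=f$ has a smooth solution with $dd^c\phi\in\Gamma_k$ and zero boundary values.

**(F4)** [Xu, Theorem 1.2 and Corollary 1.2] Let $h\in C^\infty(X)$ with $|h|\le B$. The upper envelope of the $(\chi,m)$-subharmonic functions below $h$ is a uniform limit of admissible functions $v$ satisfying
$$|dd^cv|\le C_B\big(1+\|\nabla h\|_\infty^2+\|\nabla^2h\|_\infty\big).$$

**(F5)** For smooth $h>0$, the equation $\sigma_m(\chi_u)=ch$ has an admissible solution for some $c>0$ [Sz]. The following are proved or recalled in [Xu, §9].

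- For smooth $h>0$, the equation $\sigma_m(\chi_u)=e^uh$ has an admissible solution.
- For $0\le h\in L^1$, the same equation has at most one bounded solution.
- The Hessian measure of a bounded $(\chi,m)$-subharmonic function is nonzero. It is weakly continuous under uniform convergence.

We also use the standard bounds $\|u-\sup u\|_{L^1}\le C$ and $\int\sigma_1(\chi_u)\,\omega^n\le C$ for admissible $u$.

**Lemma 1.** *Let $P\ge0$ have eigenvalues $\mu_1\ge\dots\ge\mu_n$.*

(a) *$P-c\mu_k\omega\in\bar\Gamma_k$.*

(b) *If $S\in\bar\Gamma_m$, then $\sigma_m(S+P)\ge c\,(\sigma_1(S)+\mu_1)(\mu_2\cdots\mu_n)^b$.*

(c) *If $T\in\bar\Gamma_{j+1}$, then $|T^j|\le C\sigma_j(T)$.*

*Proof.* Write $\omega=\sum\pi_j$ and $P=\sum\mu_j\pi_j$, with $\pi_j\ge0$ of rank one. The form $\Pi_k=\pi_1+\dots+\pi_k$ lies in the open cone $\Gamma_k$, so $\Pi_k-c\omega\in\bar\Gamma_k$. Since $P\ge\mu_k\Pi_k$, (a) follows.

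Expanding $P^{m-1}$ and using (F1) on each term gives
$$S\wedge P^{m-1}\wedge\omega^{n-m}\ge\mu_2\cdots\mu_m\,S\wedge\Pi_m^{m-1}\wedge\omega^{n-m}\ge c\,\mu_2\cdots\mu_m\,\sigma_1(S)\,\omega^n.$$
Also $\sigma_m(P)\ge c\mu_1\cdots\mu_m$ and $\mu_2\cdots\mu_m\ge(\mu_2\cdots\mu_n)^b$. This proves (b).

Part (c) is standard. Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $T$. Deleting an eigenvalue maps $\bar\Gamma_{l+1}$ into $\bar\Gamma_l$. Hence $\sigma_j(T)\ge c\lambda_1\cdots\lambda_{j-1}(\lambda_j+\dots+\lambda_n)$ and $(\lambda_j,\dots,\lambda_n)\in\bar\Gamma_2$. The latter gives $|\lambda_l|\le\lambda_j+\dots+\lambda_n\le n\lambda_j$ for $l\ge j$, and (c) follows. ∎

**Lemma 2 (projections).** *Let $\kappa>1$ and $1\le d\le n$. Let $E\subset\bar B_1\subset\mathbb C^n$ be compact, and suppose each coordinate projection of $E$ to $\mathbb C^d$ has measure at most $\tau>0$. Then there is a smooth psh $\psi$ on $B_2$, with $-1\le\psi\le0$, such that on $E$ the product of the $d$ smallest eigenvalues of $dd^c\psi$ is at least $c\tau^{-1/\kappa}$.*

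*Proof.* For each coordinate projection $\pi$, apply (F2) to $\tau^{-1/\kappa}\mathbf 1_{\pi(E)}$ to get $\psi_\pi$. Let $\psi$ be the average of the functions $\psi_\pi\circ\pi$. At a point of $E$, let $W$ be spanned by eigenvectors for the $d$ smallest eigenvalues. By Cauchy–Binet, $|\det\pi|_W|^2\ge\binom nd^{-1}$ for some $\pi$. Hence $\det(dd^c\psi|_W)\ge c\tau^{-1/\kappa}$. ∎

**Gluing.** For real functions $\zeta,g$, and $\xi=\zeta\partial g+2\partial\zeta$, we have
$$dd^c(\zeta^2e^g)=e^g\big(\zeta^2dd^cg+i\xi\wedge\bar\xi+2\zeta\,dd^c\zeta-2i\partial\zeta\wedge\bar\partial\zeta\big).\tag{3}$$

Fix finitely many charts $B_2$, indexed by $q$, whose balls $B_{1/2}$ cover $X$. Take them so small that in each one $\omega$ is a constant multiple of a metric as in Theorem C. Fix cutoffs $0\le\zeta_q\le1$, compactly supported in $B_1$ and equal to $1$ on $B_{1/2}$.

Suppose that $-1\le\phi_q\le0$ and $dd^c\phi_q\in\bar\Gamma_k$ on $B_1$. By (3), the function $\psi=c\sum\zeta_q^2e^{\phi_q}$ satisfies
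$$0\le\psi\le1,\qquad \omega_\psi-c'dd^c\phi_q\in\bar\Gamma_k\ \text{ on the $q$-th ball }B_{1/2}.\tag{4}$$

## 3. The potential estimate

In this section $\|\omega-\beta\|_{C^2}\le\varepsilon_0$ with $\varepsilon_0$ small, and $\rho=|z|^2-9$.

**Lemma 3.** *Let $u\in C^\infty(\bar B_3)$ with $T=dd^cu\in\bar\Gamma_k$.*

(a) *$\int_{B_2}\sigma_j(T)\le C\|u\|_\infty^{j-1}\|u\|_{L^1}$ for $1\le j\le k$.*

(b) *If $u=0$ on $\partial B_3$, then $\int_{B_3}|u|^k\le C\int_{B_3}\sigma_k(T)$.*

(c) *If $u=0$ on $\partial B_3$ and $\sigma_k(T)\le1$, then $[u]_\gamma\le C$ for $\gamma=1/(2n+1)$.*

*Proof.* (a) For a cutoff $\zeta$, Lemma 1(c) gives
$$\int\zeta\,T^j\wedge\omega^{n-j}=\int u\,T^{j-1}\wedge dd^c(\zeta\omega^{n-j})\le C\int_{\operatorname{supp}\zeta}|u|\,\sigma_{j-1}(T).$$
Iterate this with nested cutoffs.

(b) We have $u\le0$. Put $I_j=\int(-u)^{k-j}T^j\wedge\omega^{n-j}$, and let $j<k$. Since $dd^c(\rho\,\omega^{n-j-1})=\omega^{n-j}+O(\varepsilon_0)$, Lemma 1(c) gives
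$$\tfrac12I_j\le\int(-u)^{k-j}T^j\wedge dd^c(\rho\,\omega^{n-j-1})=\int\rho\,dd^c\big((-u)^{k-j}\big)\wedge T^j\wedge\omega^{n-j-1}\le9k\,I_{j+1}.$$
There are no boundary terms, because $u$ and $\rho$ both vanish on $\partial B_3$. In the last step we dropped the gradient term, which is nonpositive by (F1). Hence $I_0\le CI_k$.

(c) By comparison, $C\rho\le u\le0$. So $|\nabla u|\le C$ on $\partial B_3$. Choose $C$ with $u+C\ge0$. Integrating
$$2i\partial u\wedge\bar\partial u\wedge\omega^{n-1}\le dd^c\big((u+C)^2\big)\wedge\omega^{n-1}$$
by parts gives $\|\nabla u\|_{L^2}\le C$. Extend $u$ by zero.

We may assume $N=[u]_\gamma>0$. Choose $x_0,y_0\in\bar B_3$ with $u(y_0)-u(x_0)=N\delta^\gamma=:s$, where $\delta=|x_0-y_0|>0$. Put
$$E=\Big\{x\in\bar B_3:\max_{\bar B(x,4\delta)}u\ge u(x)+s/2\Big\}.$$
For $x\in E$ we have $u(x+h)-u(x)\ge s/4$ for all $h$ in some ball of radius $4^{-1/\gamma}\delta$ inside $B_{5\delta}$. Since $\|u(\cdot+h)-u\|_{L^1}\le C|h|$, averaging over $h$ gives $|E|\le C\delta/s$. By (F2) with $\kappa=2$, there is a psh $\psi$ with $-1\le\psi\le0$ and $\det(\psi_{j\bar k})\ge c(s/\delta)^{1/2}$ on $E$.

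Let $(x,y)\in\bar B_3\times\bar B_3$ maximize
$$\Theta(x,y)=u(y)-u(x)-\frac{s|x-y|^2}{4\delta^2}+\frac s{40}(\psi+\rho)(x).$$
Since $\Theta(x_0,y_0)\ge s/2$, we have $u(y)-u(x)\ge s/2$. The bound $u(y)-u(x)\le s(|x-y|/\delta)^\gamma$ forces $|x-y|\le4\delta$. Thus $x\in E$. If $x$ or $y$ lies on $\partial B_3$, then $s\le C\delta$, so $N\le C$.

Otherwise choose a complex linear map $\Phi$ with $\Phi^*\omega(y)=\omega(x)$ and $|\Phi-I|\le C\varepsilon_0\delta$. The function $z\mapsto\Theta(z,y+\Phi(z-x))$ has a local maximum at $x$. Therefore
$$T(x)\ge\Phi^*T(y)+\frac s{40}(dd^c\psi+\beta)-C\varepsilon_0^2s\beta\ge\Phi^*T(y)+\frac s{40}dd^c\psi.$$
Since $\Phi^*T(y)\in\bar\Gamma_k$, (F1) gives $1\ge cs^k(s/\delta)^{k/(2n)}$. Thus $s^{2n+1}\le C\delta$, which means $N\le C$. ∎

### Proof of Theorem C

For $k=1$ the Green function is $O(|x-y|^{2-2n})$. Each dyadic annulus contributes $O(1)$ to the potential, and so does the ball of radius $e^{-\ell}$. Hence $\|\phi\|_\infty\le C\ell$.

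Let $k\ge2$, and assume the theorem for $k-1$ with exponent $M'$. After decreasing $\varepsilon_0$, scaling allows us to use that case on $B_3$.

Let $\phi_{x,R}$ be the solution on $B(x,R)$ with zero boundary values, and put $A(R)=\sup_x\|\phi_{x,R}\|_\infty$. Comparison gives $A(R)\le Ce^{\ell}R^2$. We claim that for a suitable $M$,
$$A(R)\le\max\big\{C\ell^M,\ (1-2/\ell)^{-1}A(R/2)\big\}\qquad(0<R\le1).\tag{5}$$
Iterating (5) $\lceil\ell\rceil$ times proves the theorem, because $A(2^{-\lceil\ell\rceil})$ and $(1-2/\ell)^{-\lceil\ell\rceil}$ are bounded.

To prove (5), fix $x$ and $R$ with $A:=\|\phi_{x,R}\|_\infty\ge1$. Rescale $B(x,R)$ to $B_1$. This preserves the hypothesis on $\omega$. The new density $R^{2k}f(x+Rz)$ is at most $e^\ell$ and has mass at most $C$ on $B_3$.

In these coordinates put $\phi=\phi_{x,R}/A$ and $u=\phi_{x,3R}/A$. Then $u\le\phi$ on $B_1$ and $\min\phi=-1$. By Lemma 3(b) and (c),
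$$\|u\|_{L^1(B_3)}\le C/A,\qquad [u]_\gamma\le Ce^\ell.$$
Let $E=\{u\le-1/\ell\}\cap\bar B_1$. For $\delta=e^{-C\ell}$, we have $u\le-1/(2\ell)$ on the $\delta$-neighbourhood of $E$.

*Step 1: $E$ has small projections.* Let $d=n-k+1$, and let $\pi$ be a coordinate projection to $\mathbb C^d$. Lift Lebesgue measure on $\pi(E)$ to $E$ by a Borel section. The lifted measure gives mass at most $Cr^{2d}$ to every ball of radius $r$. Let $\nu$ be its mollification at scale $\delta$. Then
$$\int_{B_2}\nu=|\pi(E)|,\qquad\|\nu\|_{(k-1)}\le C,\qquad\nu\le e^{C\ell}.$$

Solve $\sigma_{k-1}(dd^cw)=\nu+A^{1-k}$ on $B_3$ with zero boundary values. By induction and homogeneity, $|w|\le L:=C\ell^{M'}$. Moreover,
$$w\ge2\ell L\,u+C\rho/A.$$
Indeed, this holds on $\partial B_3$ and on $\operatorname{supp}\nu$, and elsewhere the right side is a subsolution. Hence $\|w\|_{L^1}\le C\ell L/A$. Lemma 3(a), applied to $w$, gives
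$$|\pi(E)|\le C\ell L^{k-1}/A.$$

*Step 2: localization.* Put $M=(k-1)M'+2d+1$, and suppose $A\ge C\ell^M$ with $C$ large. Take $\psi$ from Lemma 2 with $\kappa=2$. On $E$, its $k$-th largest eigenvalue is at least $c\,(A/(\ell L^{k-1}))^{1/(2d)}$. By Lemma 1(a),
$$\ell^{-1}dd^c\psi-5\beta\in\bar\Gamma_k\quad\text{on }E.$$

Choose $z_0$ with $\phi(z_0)=-1$. Let $\phi'$ be the zero-boundary solution on $B(z_0,\frac12)$, divided by $A$. On $D=B_1\cap B(z_0,\frac12)$ set
$$v=\phi'+\frac{\psi-1}{\ell}-4|z-z_0|^2.$$
Then $v\le\phi$ on $\partial D$.

Suppose $v-\phi$ has a positive maximum. At that point $u\le\phi<v\le-1/\ell$, so the point lies in $E$. There $dd^c\phi\ge dd^cv$, and so $dd^c\phi-dd^c\phi'-\beta\in\bar\Gamma_k$. This contradicts $\sigma_k(dd^c\phi)=\sigma_k(dd^c\phi')$.

Hence $-1=\phi(z_0)\ge v(z_0)\ge-A(R/2)/A-2/\ell$, which proves (5). ∎

## 4. Barriers and the uniform estimate

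In Sections 4–6, $u$ is admissible, $\sup u=0$, and $f=\sigma_m(\chi_u)$. We assume (2) and $\|f\|_{L^p}\le K$ for some $p>1$. When $p>n/m$, condition (2) follows from Hölder's inequality.

**Lemma 4.** *There is $a\in(0,1]$ such that for every $\lambda\ge1$ some $\psi\in C^\infty(X)$ satisfies*
$$0\le\psi\le1,\qquad\omega_\psi\succeq0,\qquad f\le2\lambda+C\lambda^{-a}\sigma_m(\omega_\psi).$$

*Proof.* We may assume $p<\infty$. For $j\ge0$ put $f_j=\min\{(f-2^j)_+,2^j\}$. For some $a\in(0,1]$ and all $r\le1$,
$$r^{2m-2n}\int_{B(x,r)}f_j\le C\min\{r^\epsilon,\ r^{-2n}2^{-j(p-1)}\}\le C2^{-2aj}.$$
In each chart, apply Theorem C with $\ell=C(j+1)$ to a smooth positive majorant of $c\,2^{2aj}\zeta_qf_j$ that is uniformly close to it. Divide the solutions by $C(j+1)^M$ and glue them by (4). This gives $0\le\psi_j\le1$ with $\omega_{\psi_j}\succeq0$ and
$$f_j\le t_j^m\,\sigma_m(\omega_{\psi_j}),\qquad t_j=C2^{-aj/m}.$$

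Choose $J$ with $\lambda\le2^J<2\lambda$, and $J'\ge J$ with $f\le2^{J'}$. With sums over $J\le j\le J'$, put $\psi=\sum t_j\psi_j/\sum t_j$. We have $f\le2^J+\sum f_j$ and $\sum t_j\le C\lambda^{-a/m}$. Superadditivity of $\sigma_m$ completes the proof. ∎

**Lemma 5.** *$|u|\le B$, where $B$ depends only on the fixed data.*

*Proof.* We use Błocki's Alexandrov–Bakelman–Pucci (ABP) method, as in [Sz]. Fix $\eta>0$ with $\chi\succeq3\eta\omega$. Take $\psi$ from Lemma 4, with $\lambda$ fixed so that $C\lambda^{-a}\le\eta^m$.

In a coordinate ball of fixed size centred at a minimum of $u-\eta\psi$, put $w=u-\eta\psi+\eta'|z|^2$, where $\eta'>0$ is fixed with $\eta'\beta\le\eta\omega$. The ABP estimate gives a set $\mathcal P$ on which $D^2w\ge0$ and $w\le w(0)+C$, and such that $\int_{\mathcal P}\det D^2w\ge c$.

On $\mathcal P$ we have $\chi_u\succeq dd^cw+\eta\omega+\eta\omega_\psi$. Hence
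$$\eta^{m-1}\sigma_1(dd^cw)+\eta^m\sigma_m(\omega_\psi)\le f\le2\lambda+\eta^m\sigma_m(\omega_\psi).$$
So $0\le D^2w\le C$ on $\mathcal P$, and $|\mathcal P|\ge c$. Since $u\le\inf u+C$ on $\mathcal P$ and $\|u\|_{L^1}\le C$, the lemma follows. ∎

## 5. The extremal scale

The following nonlinear average almost preserves the cone, even in the presence of torsion. It also retains the local mass of the Laplacian.

**Lemma 6.** *Let $\delta$ be small and $s\ge\delta$. Suppose $|u(x)-u(y)|\le s$ whenever $\operatorname{dist}(x,y)\le\delta$. Then there is $G\in C^\infty(X)$ with $|G-u|\le Cs$ and $|\nabla G|\le Cs/\delta$, such that $S:=s^{-1}\chi_G+C\omega$ satisfies*
$$S\succeq0,\qquad\sigma_1(S)(x)\ge\frac c{s\,\delta^{2n}}\int_{B(x,\delta)}\sigma_1(\chi_u).$$

*Proof.* Fix $\varrho\in C_c^\infty(\mathbb C^n)$ equal to $1$ on a sufficiently large ball. Computing each term in its own chart, put
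$$U(x)=\sum_q\delta^{-2n}\int\zeta_q(x)^2\,\varrho\Big(\frac{y-x}\delta\Big)^2e^{u(y)/s}\,dy,\qquad G=s\log U.$$
Then $U$ is comparable to $e^{u/s}$, and $|\nabla U|\le CU/\delta$. This gives the first two bounds.

Fix $x_0$. In each chart choose complex linear maps $\Phi_h$, depending smoothly on $h$ with uniform bounds, such that $\Phi_0=I$ and $\Phi_h^*\omega(x_0+h)=\omega(x_0)$. For $x$ near $x_0$, substitute $y=x_0+h+\Phi_h(x-x_0)$. Then
$$U(x)=\sum_q\delta^{-2n}\int_{|h|\le C\delta}\zeta(x,h)^2e^{g(x,h)}\,dh,\qquad g=u(y)/s,$$
where $\zeta$ includes the square root of the Jacobian. We have $y-x=h+(\Phi_h-I)(x-x_0)$ and $\Phi_h-I=O(\delta)$. So $\zeta$ and its first two $x$-derivatives at $x_0$ are bounded independently of $\delta$.

Apply (3) under the integral. Since $\partial(\zeta^2e^g)=e^g\zeta\xi$, the Cauchy–Schwarz inequality shows that the terms $e^gi\xi\wedge\bar\xi$ together contribute at least $i\partial U\wedge\bar\partial U/U$. Therefore
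$$dd^cG(x_0)\ge\big\langle\Phi_h^*\,dd^cu(x_0+h)\big\rangle-Cs\,\omega.$$
Here $\langle\cdot\rangle$ is the average over $(q,h)$ with probability density $\delta^{-2n}\zeta^2e^g/U$.

Also $\Phi_h^*\chi(x_0+h)=\chi(x_0)+O(\delta)$, and $\delta\le s$. Hence $sS(x_0)\ge\langle\Phi_h^*\chi_u(x_0+h)\rangle$. Each $\Phi_h$ is an isometry, so it preserves $\bar\Gamma_m$ and $\sigma_1$. In at least one chart the probability density is at least $c\delta^{-2n}$ on $B(x_0,\delta)$. Both conclusions follow. ∎

**Proposition 7.** *Let $0<\alpha<1$ and $N=[u]_\alpha$. There is $N_0$ such that, if $N\ge N_0$, there exist a small $\delta>0$, a number $t=cN\delta^\alpha$, a function $w\in C^\infty(X)$ and a form $S\succeq0$ with*

(a) *$\max w=3$ and $|w(x)-w(y)|\le C(\operatorname{dist}(x,y)/\delta)^\alpha$;*

(b) *$\chi_u+t\,dd^cw\succeq t(S+2\omega)$;*

(c) *$\sigma_1(S)\ge c\delta^{-2}$ on $\{w\ge0\}$.*

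*The constants depend only on $X,\omega,\chi,m,\alpha$ and $B$.*

*Proof.* Let $\theta>0$ be a small number, to be fixed below. Until then, the constants $C$ do not depend on $\theta$.

Choose $x_0\ne y_0$ at which the seminorm $N$ is attained, and put
$$\delta=\operatorname{dist}(x_0,y_0)/\theta,\qquad s=N\delta^\alpha,\qquad t=\theta s.$$
Then $|u(x_0)-u(y_0)|=\theta^\alpha s\le2B$. So $t\le2B\theta^{1-\alpha}$, and for fixed $\theta$ we have $\delta\to0$ as $N\to\infty$. For large $N$ we also have $s\ge\delta$. Thus Lemma 6 provides $G$ and $S$.

*Step 1: a linear average.* Let $h(x)$ be the average of $u$ with weight $\varrho_0(\operatorname{dist}(x,\cdot)^2/\delta^2)$, where $\varrho_0\ge0$ is a fixed nonzero smooth function supported in $[0,1)$. Then
$$|h|\le B,\quad|h-u|\le s,\quad|\nabla h|\le C\min(s,B)/\delta,\quad|\nabla^2h|\le Cs/\delta^2.$$
We claim that there is $c_\theta>0$ such that, when $\delta$ is small in terms of $\theta$,
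$$h\ge u-t,\qquad\text{and}\qquad h(x)\ge u(x)+t\ \Longrightarrow\int_{B(x,\delta)}\sigma_1(\chi_u)\ge c_\theta s\,\delta^{2n-2}.\tag{6}$$

To see this, take any sequence of data $(u,x,s,\delta)$ with $\delta\to0$. The functions $\xi\mapsto(u(\exp_x\delta\xi)-u(x))/s$ are equicontinuous on the closed unit ball. A subsequence converges uniformly to some $u_\infty$ with $u_\infty(0)=0$.

In these coordinates the nonnegative functions $\delta^2s^{-1}\sigma_1(\chi_u)$ converge, as distributions, to a positive multiple of $\Delta u_\infty$. So $u_\infty$ is subharmonic, and it is harmonic if their masses tend to zero. Also $(h-u)(x)/s$ converges to a radial average of $u_\infty$. This average is nonnegative, and it vanishes if $u_\infty$ is harmonic. Both parts of (6) follow by contradiction.

*Step 2: the envelope.* By (6), the envelope of $h$ lies between $u-t$ and $h$. By (F4) there is an admissible $v$ with
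$$u-2t\le v\le h+t,\qquad|dd^cv|\le Cs/\delta^2.$$
In particular $|v-u|\le2s$ and $|v|\le C$. The interior gradient estimate for the Chern Laplacian on balls of radius $\delta$ gives $|\nabla v|\le Cs/\delta$. Hence $|v(x_0)-v(y_0)|\le Ct$. Since $|u(x_0)-u(y_0)|=\theta^{\alpha-1}t$ and $v-u\ge-2t$, we get
$$\max(v-u)\ge(\theta^{\alpha-1}-C)\,t.\tag{7}$$

*Step 3: mixing.* Put $W=(1-\theta-C_1t)v+\theta G$. Choose $C_1$ large, using that $\chi$ lies in the open cone. For small $\theta$ the coefficient of $v$ is positive, so
$$\chi_W\succeq\theta\chi_G+C_1t\chi\succeq t(S+2\omega),\qquad|W-v|\le Ct.$$
Define
$$w=3+\frac{W-u-\max(W-u)}t.$$
This gives (b). On $\{w\ge0\}$, (7) yields $h-u\ge v-u-t\ge(\theta^{\alpha-1}-C)t$.

Now fix $\theta$ so small that $\theta^{\alpha-1}-C\ge1$, and then fix $N_0$. Part (c) follows from (6) and Lemma 6. Part (a) follows from $|W-u|\le Cs$, $|\nabla W|\le Cs/\delta$ and $[u]_\alpha=s\delta^{-\alpha}$. ∎

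Let $\psi$ be smooth, with $0\le\psi\le1$ and $\omega_\psi\succeq0$. At a maximum point of $w+\psi$ we have $w\ge2$ and $dd^c(w+\psi)\le0$. So at that point
$$f\ge cN^m\delta^{m\alpha}\,\sigma_m(S+\omega+\omega_\psi),\qquad\sigma_1(S)\ge c\delta^{-2}.\tag{8}$$

## 6. A priori Hölder estimates

In each case below we bound $N=[u]_\alpha$. We may assume $N\ge N_0$.

### 6.1. The estimate for Theorem A

Take $\alpha=a/m$, and take $\psi$ from Lemma 4 with $\lambda=1/\delta$. Then (8) gives
$$cN^m\delta^a\big(\delta^{-2}+\sigma_m(\omega_\psi)\big)\le f\le C\delta^a\big(\delta^{-2}+\sigma_m(\omega_\psi)\big).$$
Hence $N\le C$.

### 6.2. The estimate for Theorem B(1)

If $p=\infty$, take $\psi=0$ in (8). This gives $N^m\delta^{m\alpha-2}\le C$, so $N\le C$ whenever $\alpha\le2/m$ and $\alpha<1$.

Let $p<\infty$ and $\alpha<\alpha_*$. Choose $\kappa>1$ with
$$m\alpha p\le\min\{2p-2\kappa,\ 2mp-2n\kappa\}.$$
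In particular $\kappa n/m<p$. Put $F=\delta^{-m\alpha}f$, and define
$$g=\begin{cases}0,&F<\delta^{-2},\\ \delta^{-2}(\delta^2F)^{1/b},&\delta^{-2}\le F\le\delta^{-2m},\\ F^{n/m},&F\ge\delta^{-2m}.\end{cases}$$
On each of the last two ranges, $g^\kappa/F^p$ is a constant times a power of $F$, and on the last it is decreasing. So it is largest at $F=\delta^{-2}$ or at $F=\delta^{-2m}$. Therefore
$$\int g^\kappa\le\delta^{-m\alpha p}\max\{\delta^{2p-2\kappa},\delta^{2mp-2n\kappa}\}\int f^p\le C.$$

By (F2) and (4), there is $0\le\psi\le1$ with $\omega_\psi\ge0$ and $D:=\sigma_n(\omega_\psi)\ge cg$. Let $\mu_1$ be the largest eigenvalue of $\omega_\psi$. We use Lemma 1(b), the inequality $\delta^{-2}+\mu_1\ge\delta^{-2(1-b)}\mu_1^b$, and (F1). At the point in (8) they give
$$\sigma_m(S+\omega+\omega_\psi)\ge c\max\{\delta^{-2},\ \delta^{-2}(\delta^2D)^b,\ D^{m/n}\}\ge cF.$$
Thus (8) gives $F\ge cN^mF$. Since $F>0$, we get $N\le C$.

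### 6.3. The endpoint: Theorem B(2)

Assume $d\omega=d\chi=0$ and $p<\infty$, and take $\alpha=\alpha_*<1$. Fix a maximum point of $w$. For $0\le y\le2$, let $E_y$ be the component of $\{w>y\}$ containing it.

Let $0\le y<y+2\tau\le2$, and put $r=c\tau^{1/\alpha}\delta$. By Proposition 7(a), the $r$-neighbourhood of $\overline{E_{y+\tau}}$ lies in $E_y$. By Fubini's theorem, in each chart every coordinate projection of $\overline{E_{y+\tau}}\cap\bar B_1$ to $\mathbb C^{n-1}$ has measure at most $C|E_y|/r^2$.

Suppose that $\psi$ is smooth near $\overline{E_{y+\tau}}$, with $0\le\psi\le1$ and $\omega_\psi\ge0$. Suppose also that the eigenvalues of $\omega_\psi$ satisfy $\mu_2\cdots\mu_n\ge Q$ on $E_{y+\tau}$. For any fixed $\kappa>1$, Lemma 2 and (4) provide such a function with
$$Q=c\,\big(r^2/|E_y|\big)^{1/\kappa}.\tag{9}$$

Put $g=w+\tau\psi-y-2\tau$ and $\Omega=E_{y+\tau}\cap\{g>0\}$. Then $E_{y+2\tau}\subset\Omega\subset E_y$, and $g=0$ on $\partial\Omega$. On $\Omega$,
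$$\chi_u+t\,dd^cg\succeq t(S+\omega+\tau\omega_\psi).$$
Because $\omega$ and $\chi$ are closed, the integral comparison principle gives
$$\int_\Omega\sigma_m(\chi_u+t\,dd^cg)\,\omega^n\le\int_\Omega f\,\omega^n.$$
Lemma 1(b), Proposition 7(c) and Hölder's inequality now yield
$$N^m\delta^{m\alpha-2}\,\tau^{m-1}\max(1,Q^b)\,|E_{y+2\tau}|\le C|E_y|^{1-1/p}.\tag{10}$$

In both cases below, (10) gives an inequality
$$V(y+2\tau)\le CN^{-m}\tau^{-C}V(y)^\gamma\tag{11}$$
for a normalized volume $V$. If $0<\gamma<1$, iterate (11) along the levels $2^{-j}$. Since $V$ is bounded, the factor $V(2^{-j})^{\gamma^j}$ has upper limit at most $1$. We obtain
$$V(1)\le CN^{-m/(1-\gamma)}.\tag{12}$$

**Case 1: $b>1/p$.** Here $m\alpha=2-2/p$. Put $V(y)=|E_y|/\delta^2$. By (9) and (10), inequality (11) holds both with $\gamma=1-1/p$ and with $\gamma=1-1/p+b/\kappa$. The first exponent gives (12). The second exceeds $1$ when $\kappa$ is close to $1$.

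If $N$ is large, then $V(1)$ is small by (12). De Giorgi's iteration with the second exponent, along the levels $2-2^{-j}$, then gives $V(2)=0$. This contradicts $\max w=3$. Hence $N\le C$.

**Case 2: $b<1/p$.** Here $m\alpha=2m-2n/p$. Put $V(y)=|E_y|/\delta^{2n}$. By Proposition 7(a), $V\ge c$ on $[0,2]$.

The set $E_{y+\tau}$ is connected, and its $r$-neighbourhood lies in $E_y$. So its diameter is at most $C|E_y|r^{1-2n}$. Put $R=C\tau^{-2n/\alpha}V(y)\,\delta$ with $C$ large.

If $R$ is below a fixed small constant, then $\overline{E_{y+\tau}}$ lies in a coordinate ball of radius $R$. Lemma 2, rescaled to that ball, gives a function $\psi$ with
$$Q=c\,R^{-(2n-2)(1-1/\kappa)}\big(r^2/|E_y|\big)^{1/\kappa}.$$
For larger $R$ the same bound follows from (9). In either case
$$Q^b\ge c\,\tau^C\delta^{2-2m}V(y)^{-b'},\qquad b'=b\Big(\frac1\kappa+(2n-2)\Big(1-\frac1\kappa\Big)\Big).$$
The powers of $\delta$ in (10) cancel, and (11) holds with $\gamma=1-1/p+b'$. For $\kappa$ close to $1$ we have $\gamma<1$. Now (12) and $V(1)\ge c$ give $N\le C$.

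## 7. Completion of the proofs

### Weak solutions

We follow the approximation scheme of [LPT, Xu]. Let $u$ solve (1), with $f$ satisfying the hypotheses of one of the estimates in Section 6. Then $h=e^{-u}f$ satisfies hypotheses of the same form. Mollifying in charts and adding small constants gives smooth $h_l>0$ that converge to $h$ in $L^1$ and satisfy the $L^p$ bound and (2) uniformly.

Solve $\sigma_m(\chi_{u_l})=e^{u_l}h_l$, and put $M_l=\sup u_l$. By Maclaurin's inequality,
$$e^{M_l/m}\int e^{(u_l-M_l)/m}h_l^{1/m}\,\omega^n\le C.$$
The integral is bounded below, because $h\not\equiv0$ by (F5), $h_l\to h$ in $L^1$, and $\|u_l-M_l\|_{L^1}\le C$. Hence $M_l\le C$. By Sections 4–6, the functions $u_l-M_l$ are bounded in $C^\alpha$.

If $M_l\to-\infty$ along a subsequence, then a uniform limit of $u_l-M_l$ has zero Hessian measure, contradicting (F5). So a subsequence of $u_l$ converges uniformly to some $u_\infty\in C^\alpha$ with Hessian measure $e^{u_\infty}h\,\omega^n$. By uniqueness, $u_\infty=u$.

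For the dependence of the constants, repeat the argument with $h_l'=e^{-u_l}f_l$, where $f_l$ regularizes $f$ in the same way. The new solutions also converge uniformly to $u$. Their densities are therefore eventually at most $2f_l$, and the bound on $[u]_\alpha$ depends only on the stated data.

This proves sufficiency in Theorem A, and parts 1 and 2 of Theorem B.

For existence in Theorem A, solve $\sigma_m(\chi_{u_l})=c_lf_l$ with $\sup u_l=0$. Maclaurin's inequality bounds $c_l$ from above. By Section 6.1, a subsequence converges uniformly to a Hölder continuous solution with density $cf$. By (F5), $c>0$.

### Necessity in Theorem A

Let $u\in C^\alpha$ be a solution, with $0<\alpha\le1$, and let $r$ be small. In a chart, $w=u-u(x)+C|z-x|^2$ is $m$-subharmonic with respect to $\omega$, and $|w|\le Cr^\alpha$ on $B(x,3r)$. It is locally a decreasing, hence uniform, limit of smooth $m$-subharmonic functions $w_l$ [KN2, Proposition 2.9].

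The measure $f\omega^n$ is the weak limit of $(dd^cw_l+\chi-C\beta)^m\wedge\omega^{n-m}$. By Lemma 1(c), these forms are bounded by $C\sum_{j\le m}\sigma_j(dd^cw_l)\,\omega^n$. Lemma 3(a), rescaled, gives
$$\int_{B(x,r)}f\,\omega^n\le C\sum_{j=0}^mr^{2n-2j+j\alpha}\le Cr^{2n-2m+m\alpha}.$$
This is (2), and Theorem A is proved. ∎

### Sharpness: Theorem B(3)

Choose coordinates and a small $r$ such that $\omega=dd^c\varphi$, with $\frac12|z|^2\le\varphi\le2|z|^2$ on $B_{10r}$. Let $\phi\ge0$ be a continuous psh function on $\mathbb C^n$ that is $C^2$ outside $\bar B_r$. For small $\eta>0$ and a suitable regularized maximum, the function
$$u=\widetilde\max(\varphi,\ 10r^2+\eta\phi)-\varphi$$
extends by zero to an $\omega$-psh function on $X$. It is $C^2$ outside $\bar B_r$, and it equals $10r^2+\eta\phi-\varphi$ on $B_{2r}$.

So it suffices to find such a $\phi$ that is not $C^\alpha$ near $0$ and whose Hessian measure has an $L^p$ density. Hessian measures of bounded psh functions do not charge $\{z_1=0\}$, so we may compute off this hyperplane.

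Fix $\gamma\in(\alpha_*,\alpha)$. If $\gamma>2-\frac{2n}{mp}$, take $\phi=|z|^\gamma$. Its density is $O(|z|^{m(\gamma-2)})$, which lies in $L^p$.

Otherwise $\gamma>\frac2m(1-\frac1p)$, and we use a variant of Pliś's example. Write $z=(z_1,z')$, take $L$ large, and put
$$\phi=D^{\gamma/2},\qquad D=|z_1|^2+(|z'|^2-r^2)_+^L.$$
This is the $\ell^{2/\gamma}$ norm of the pair of nonnegative psh functions $|z_1|^\gamma$ and $(|z'|^2-r^2)_+^{L\gamma/2}$, so it is psh. Near $0$ it equals $|z_1|^\gamma$, which is not $C^\alpha$.

Concavity of $D\mapsto D^{\gamma/2}$ gives $\phi_{1\bar1}\le CD^{\gamma/2-1}$, and $\phi_{j\bar j}\le CD^{\gamma/2-2/L}$ for $j\ge2$. Hadamard's inequality for the principal minors yields
$$\sigma_m(dd^c\phi)\le CD^{m\gamma/2-1-2m/L}\le C\big(1+|z_1|^{m\gamma-2-4m/L}\big).$$
Since $m\gamma>2-2/p$, this lies in $L^p$ for large $L$. Theorem B is proved. ∎
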